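\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\At}{\widetilde{A}_2}
\newcommand{\G}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\Nr}{\mathrm{Nr}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}

\title[The number of $\At$ groups]{The number of $\At$ groups and triangle presentations over twisted fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cN(q)$ be the number of quasi-isometry classes of groups acting simply transitively, by type-rotating automorphisms, on the vertices of an $\At$ building of order $q$. We prove that $\log \cN(q)=O(q^3\log q)$, and that this order of magnitude is attained as $q$ runs through the powers of $64$. We also show that $\cN(q)$ grows super-exponentially along all prime powers $q\equiv 1 \pmod 6$.
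\end{abstract}

\maketitle

\section{Introduction}

\subsection{Vertex-regular lattices in products of trees}
A group acting simply transitively on the vertices of a product of two regular trees of degrees $m$ and $n$, without exchanging the factors, is called a BMW group of degree $(m,n)$. There are finitely many such groups of each degree, and Caprace \cite[Problem 4.26]{Caprace} asked how fast the number of their commensurability classes grows. Lazarovich, Levcovitz and Margolis \cite{LLM} gave the following answer:

\begin{thm}\label{thmLLM}
There are constants $0<\alpha<\beta$ such that, for all large $m$ and $n$, the number of commensurability classes of BMW groups of degree $(m,n)$ lies between $(mn)^{\alpha mn}$ and $(mn)^{\beta mn}$.
\end{thm}

A product of two trees is a reducible Euclidean building. Its vertex links are complete bipartite graphs, and this leaves a great deal of freedom in the choice of defining relations. In an irreducible building the links are sparse, and it is already difficult to write down one vertex-regular lattice.

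\subsection{Vertex-regular lattices in $\At$ buildings}
An \textit{$\At$ building of order $q$} is a simply connected triangle complex whose vertex links are incidence graphs of projective planes of order $q$. An \textit{$\At$ group of order $q$} is a group of type-rotating automorphisms of such a building which is simply transitive on the vertices. We call the group \textit{exotic} if its building is not the Bruhat--Tits building of $\mathrm{PGL}_3$ over a (possibly skew) local field. Denote by $\cN(q)$ the number of quasi-isometry classes of $\At$ groups of order $q$. The counterpart of Caprace's question is:

\begin{problem}\label{prob}
Determine the growth of $\cN(q)$.
\end{problem}

Cartwright, Mantero, Steger and Zappa \cite{CMSZ} described $\At$ groups by combinatorial data called triangle presentations. They classified these for $q=2,3$ and constructed arithmetic examples for every prime power $q$. Radu \cite{Radu} found an example of order $9$ with non-Desarguesian links. Exotic $\At$ groups of arbitrarily large order were first obtained by Lou\'e \cite{Loue}, whose theorem gives $\cN(q)\geq 2^{(1/3-o(1))q}$ for prime powers $q$. For the panel-regular lattices of Essert \cite{Essert}, which have vertex stabilizers of order $q^2+q+1$, Witzel \cite{Witzel} showed that there are at least $q^{(2-o(1))q}$ isomorphism classes.

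Our main theorem determines the maximal order of magnitude of $\log\cN(q)$.

\begin{thm}\label{thmMain}\hfill
\begin{enumerate}
\item The number of isomorphism classes of $\At$ groups of order $q$ is at most $q^{q^3/6}\, 2^{O(q^3)}$.
\item Let $q=r^e$, where $r$ is a power of $4$ and $e\geq 3$ is odd. If $q$ exceeds an absolute constant, then there are at least $r^{3\cdot 10^{-7}q^3}$ pairwise non-quasi-isometric exotic $\At$ groups of order $q$.
\end{enumerate}
In particular, as $q\to\infty$ through the powers of $64$,
$$
q^{10^{-7}q^3}\leq \cN(q)\leq q^{(1/6+o(1))q^3}.
$$
\end{thm}

Since commensurable groups are quasi-isometric, the same bounds hold for commensurability classes and for isomorphism classes. Thus, for the powers of $64$, and more generally for each fixed $e$, Problem \ref{prob} is answered with the same precision as in Theorem \ref{thmLLM}. We have made no attempt to optimize the constant $10^{-7}$.

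The proof of (2) needs characteristic $2$ and a proper subfield, and we do not know the order of magnitude of $\log\cN(q)$ when $q$ is prime. For primes congruent to $1$ modulo $3$, a different construction shows at least that the growth is super-exponential:

\begin{prop}\label{propOdd}
For every sufficiently large prime power $q\equiv 1\pmod 6$ there are at least $q^{q/200}$ pairwise non-quasi-isometric exotic $\At$ groups of order $q$.
\end{prop}

Let us describe the proof of Theorem \ref{thmMain}. A bijection $\la$ from the points to the lines of a projective plane defines a directed graph with about $q^3$ arrows, and a triangle presentation is a decomposition of this graph into directed triangles. An eigenvalue estimate shows that an arrow lies on average in $O(\sqrt q)$ triangles, and this leads to the upper bound. For the lower bound we need a graph in which the number of triangles through a typical arrow is a positive power of $q$, and which also has an exact decomposition. In Section \ref{sTF} we obtain one by modifying a Cayley graph of a $2$-group of order $q^2$ along a suitable curve. A typical arrow lies in $r-1$ additional triangles, each of which can be brought into the decomposition by a change of \textit{bounded} size. In Section \ref{sProof} we make on the order of $q^3$ such changes independently. By the results of Section \ref{sTP}, only $2^{o(q^3)}$ of the resulting presentations can lie in one quasi-isometry class.

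\begin{rem}
The idea of re-triangulating a Cayley graph on individual cosets of a subgroup is due to Lou\'e \cite[\S 2]{Loue}, who chooses between two options for each piece. Graphs with many triangles and without bipartite $4$-cycles are the subject of a problem of Fischer and Matou\v{s}ek \cite{FM}, and the bound $O(\sqrt q)$ above corresponds to their upper bound. Coulter, Matthews and Timmons \cite{CMT} constructed such graphs from planar polynomials; see also \cite{FX}. Those papers do not require the triangles to decompose the graph.
\end{rem}

\section{Triangle presentations and buildings}\label{sTP}

\subsection{Notation}
We denote by $\Pi$ a projective plane of order $q$, and by $P$ its set of points, so $\#P=N:=q^2+q+1$. Lines are regarded as subsets of $P$. The \textit{rotations} of a triple $(x,y,z)$ are $(x,y,z)$, $(y,z,x)$, $(z,x,y)$. All implied constants are absolute.

\subsection{Triangle presentations}
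Let $\la$ be a bijection from $P$ to the set of lines. A pair $(x,y)$ with $y\in \la(x)$ is called an \textit{arrow} of $\la$ and is written $x\to y$.

\begin{defn}
A \textit{decomposition} of a set $E\subset P^2$ is a set $\cT\subset P^3$, closed under rotations, which is mapped bijectively onto $E$ by $(x,y,z)\mapsto (x,y)$. A \textit{triangle presentation} over $\Pi$ compatible with $\la$ is a decomposition of the set of all arrows of $\la$.
\end{defn}

Triples $(x,x,x)$ are allowed. A union of decompositions of disjoint sets is a decomposition of their union. To a triangle presentation one attaches the group
$$
\G_\cT=\langle a_x\ (x\in P)\mid a_xa_ya_z=1 \text{ for } (x,y,z)\in \cT\rangle .
$$

\begin{thm}[{\cite[Part I, \S 3]{CMSZ}}]\label{thmCMSZ}
The Cayley graph of $\G_\cT$ with respect to the $a_x^{\pm1}$ is the $1$-skeleton of an $\At$ building $\Delta_\cT$, on which $\G_\cT$ acts as an $\At$ group. For each $g\in \G_\cT$, the map
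$$
\phi_g:\quad x\mapsto ga_x,\qquad \la(x)\mapsto ga_x^{-1}
$$
is an isomorphism from the incidence graph of $\Pi$ onto the link of $g$. Every $\At$ group of order $q$ arises in this way from some plane of order $q$.
\end{thm}

\subsection{Distinguishing the groups}
We use the quasi-isometric rigidity of buildings in the following form.

\begin{thm}[{\cite{KL}, \cite[Thm. III]{KW}}]\label{thmQI}
Two quasi-isometric thick $\At$ buildings are isomorphic.
\end{thm}

For a triangle presentation $\cT$ compatible with $\la$, and a point $x\in P$, put
$$
m_x(\cT)=\{(y,\la(z))\mid (x,y,z)\in \cT\}.
$$

\begin{prop}\label{propQI}
Let $\cF$ be a set of triangle presentations over $\Pi$, and let $\nu$ be the number of quasi-isometry classes of exotic groups among the $\G_\cT$, $\cT\in \cF$.
\begin{enumerate}
\item If all members of $\cF$ are compatible with the same $\la$, then
$$\nu\geq q^{-O(q^2\log q)}\,\#\cF-q^{O(\log^2q)}.$$
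\item For any $x\in P$, we have
$$\nu\geq q^{-O(\log q)}\,\#\{m_x(\cT)\mid \cT\in\cF\}-q^{O(\log^2q)}.$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $B_\cT$ be the full subcomplex of $\Delta_\cT$ on the vertices at graph distance at most $2$ from $1$, with $1$ as base point. If $\G_\cT$ and $\G_{\cT'}$ are quasi-isometric, then $B_\cT\cong B_{\cT'}$, by Theorem \ref{thmQI} and vertex-transitivity.

In a Bruhat--Tits building over a valuation ring $\mathcal O$ with maximal ideal $\mathfrak m$, this ball is described by the submodules of $(\mathcal O/\mathfrak m^2)^3$. Hence it depends only on the ring $\mathcal O/\mathfrak m^2$, which has $q^2$ elements. Such a ring is determined by its additive group and the products of at most $2\log_2q$ additive generators. So only $q^{O(\log^2 q)}$ balls occur in Bruhat--Tits buildings of order $q$. It remains to bound from below the number of isomorphism types among the $B_\cT$.

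Let $A$ be the number of automorphisms of the incidence graph of $\Pi$. A proper subplane of a plane of order $n$ has order at most $\sqrt n$; see \cite[Thm. 3.7]{HP}. Therefore $\Pi$ is generated by $O(\log q)$ points, and $A\leq q^{O(\log q)}$. By Theorem \ref{thmCMSZ}, we have $(x,y,z)\in\cT$ if and only if $a_xa_y=a_z^{-1}$. Thus
$$
m_x(\cT)=\{(y,\ell)\mid y\in P,\ \ell\text{ a line},\ \phi_{\phi_1(x)}(y)=\phi_1(\ell)\}.
$$
Fix a pointed complex $B$, and suppose $B_\cT\cong B$. The links of $1$ and of its neighbours lie in $B_\cT$, so the maps $\phi_1$ and $\phi_{\phi_1(x)}$ can be transported to $B$. There are at most $A$ possibilities for the first, and then at most $A$ for the second. Hence $m_x(\cT)$ takes at most $A^2$ values, which proves (2). Likewise the family $(m_x(\cT))_{x\in P}$ takes at most $A^{N+1}$ values. This family and $\la$ determine $\cT$, which proves (1).
\end{proof}

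\section{Triangle presentations over twisted fields}\label{sTF}

Throughout this section $q=r^e$, where $r$ is a power of $4$ and $e\geq3$ is odd. Put $F=\F_q$ and $K=\F_r$, and let $\Nr$ and $\Tr$ be the norm and trace from $F$ to $K$. Fix $\omega\in\F_4\subset K$ with $\omega^2+\omega+1=0$.

\subsection{A twisted multiplication}

\begin{lem}\label{lemKappa}
There is $\kappa\in F$ with $\Nr(\kappa)=1$ and $\Nr(1+\omega\kappa)\neq \Nr(\omega+\kappa)$.
\end{lem}

\begin{proof}
Let $n=1+r+\dots+r^{e-1}$. The elements of norm $1$ are the $n$ distinct roots of $X^n+1$. We need one of them which is not a root of
$$
f(X)=\prod_{i=0}^{e-1}(1+\omega X^{r^i})+\prod_{i=0}^{e-1}(\omega+X^{r^i}).
$$
As $\deg f\leq n$, it suffices to see that $f$ is not a scalar multiple of $X^n+1$. The coefficients of $X$ and $X^{1+r}$ in $f$ are $\omega+\omega^{e-1}$ and $\omega^2+\omega^{e-2}$. The first vanishes only if $e\equiv2\pmod 3$, and the second only if $e\equiv1\pmod 3$. Since $1+r<n$, the lemma follows.
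\end{proof}

\begin{notn}
Fix such a $\kappa$, and put $\alpha=1+\omega\kappa$, $\beta=\omega+\kappa$, $\delta=\alpha+\beta$. Since $\alpha\neq\beta$, we have $\delta\neq0$ and $\kappa\neq1$. Define a $K$-bilinear product on $F$ by
$$
x*y=\alpha x^ry+\beta xy^r .
$$
Products of this form define Albert's twisted fields \cite{Albert}.
\end{notn}

\begin{lem}\label{lemStar}
The product $*$ has the following properties:
\begin{enumerate}
\item If $x*y=0$, then $x=0$ or $y=0$.
\item The map $u\mapsto u*u$ is a permutation of $F$.
\item For each $u\neq0$, there are exactly $r-1$ elements $v\in F\setminus \F_4u$ with
\begin{equation}\label{eqTri}
u*u+v*u+v*v=0.
\end{equation}
\item There is a function $\gamma:F\to F$ such that, for all $x\in F$ and $u\neq0$,
$$
\gamma(x+u)+\gamma(x)+x*u\notin K\cdot(u*u).
$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $\alpha x^ry=\beta xy^r$ and $xy\neq0$, then taking norms gives $\Nr(\alpha)=\Nr(\beta)$, contrary to the choice of $\kappa$.

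(2) We have $u*u=\delta u^{r+1}$. The number $r+1$ is odd and $q-1\equiv-2\pmod{r+1}$, so $r+1$ is coprime to $q-1$.

(3) Put $a=v+\omega u$ and $b=v+\omega^2u$, so that $u=a+b$ and $v=\omega^2a+\omega b$. Expanding, and using $\alpha+\omega\beta=\omega$ and $\beta+\omega\alpha=\omega\kappa$, we get
$$
u*u+v*u+v*v=\omega\,(b*a+\omega\, a*b)=\omega^2(ab^r+\kappa a^rb).
$$
The solutions with $ab=0$ lie in $\F_4u$. The other solutions are given by $b=\zeta a$ with $\zeta^{r-1}=\kappa$. As $\Nr(\kappa)=1$, there are exactly $r-1$ such $\zeta$ in $F$, and none of them lies in $K$ because $\kappa\neq1$. Each gives one solution $v=\omega u+u/(1+\zeta)$. These are distinct and do not lie in $Ku$.

(4) Choose $w\in F\setminus K$ and put $\mu=(w+w^r)/\delta\neq 0$. Replacing $w$ by $w+1$ does not change $\mu$, and $\Tr(1)=1$ because $e$ is odd. So we may assume that $\Tr(\mu\beta+w)\neq0$. Let $\epsilon=\beta+w/\mu$ and $\gamma(x)=\epsilon x^{r+1}$. Then $\mu(\epsilon+\beta)=w$ and $\mu(\epsilon+\alpha)=w^r$. Writing $x=\xi u$, we find
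$$
\frac{\mu}{u^{r+1}}\bigl(\gamma(x+u)+\gamma(x)+x*u\bigr)=(w\xi)^r+w\xi+(\mu\beta+w),
$$
which has non-zero trace. On the other hand, for $k\in K$ the element $\mu k(u*u)/u^{r+1}=k(w+w^r)$ has trace zero.
\end{proof}

\subsection{The plane and the bijection $\la$}
Let $U$ be the set $F\times F$ with the group law
$$
(x,s)(y,t)=(x+y,\ s+t+x*y).
$$
For $u\in F$, put $d_u=(u,0)$. Then
\begin{equation}\label{eqd}
d_u^2=(0,u*u),\qquad d_ud_vd_{u+v}=(0,\ u*u+v*u+v*v).
\end{equation}
For $u\neq0$, the set $H_u=\F_4u\times\F_4(u*u)$ is an abelian subgroup of order $16$ which depends only on $\F_4u$. By (\ref{eqd}),
\begin{equation}\label{eqH}
H_u=\langle d_u\rangle\times\langle d_{\omega u}\rangle\cong(\Z/4\Z)^2,\qquad d_ud_{\omega u}d_{\omega^2u}=1 .
\end{equation}
Put $z_x=(x,\gamma(x))$ and $Z=\{z_x\mid x\in F\}$. We have
$$z_x^{-1}z_{x+u}=(u,\ \gamma(x+u)+\gamma(x)+x*u),$$
so Lemma \ref{lemStar} (4) implies:
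\begin{equation}\label{eqZ}
\text{every left coset of every $H_u$ contains at most one point of $Z$.}
\end{equation}

Let $P=U\sqcup\{\infty_x\mid x\in F\}\sqcup\{\infty\}$. By Lemma \ref{lemStar} (1), the sets
$$
\{(y,\,x*y+k)\mid y\in F\}\cup\{\infty_x\},\qquad V_x=(\{x\}\times F)\cup\{\infty\},\qquad P\setminus U,
$$
where $x,k\in F$, are the lines of a projective plane $\Pi$ of order $q$. Each line of the first kind is equal to
$$
\ell(g)=\{gd_u\mid u\in F\}\cup\{\infty_x\}
$$
for exactly one $g=(x,s)\in U$, namely the one with $s=k+x*x$. We can therefore define a bijection from points to lines by
$$
\la(g)=\ell(g)\ \ (g\in U\setminus Z),\quad \la(z_x)=V_x,\quad \la(\infty_x)=\ell(z_x),\quad \la(\infty)=P\setminus U.
$$
By Lemma \ref{lemStar} (2), each point of $\{x\}\times F$ is uniquely of the form $z_xd_u^2$. Hence the arrows of $\la$, each listed once, are as follows, with $x,u\in F$ and $g\in U\setminus Z$:
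\begin{equation}\label{eqArrows}
\begin{aligned}
&g\to gd_u, &\qquad& z_xd_u^2\to\infty_x\quad (u\neq0),\\
&z_x\to z_xd_u^2, && z_x\to\infty,\\
&\infty_x\to z_xd_u, && \infty_x\to\infty_x,\\
&\infty\to\infty_x, && \infty\to\infty .
\end{aligned}
\end{equation}

\begin{rem}
If $3\mid e$, one can take $\kappa=\omega$. Then $x*y=\omega x^ry$, and $\Pi$ is the Desarguesian plane.
\end{rem}

\subsection{A first presentation}

\begin{defn}
Let $u\neq0$, and let $C$ be a left coset of $H_u$. The set of $48$ pairs
$$
\{(g,gd_v)\mid g\in C,\ v\in\F_4^\times u\}
$$
is called a \textit{cell}. The cell is \textit{clean} if $C\cap Z=\emptyset$.
\end{defn}

The cells partition the set of all pairs $(g,gd_u)$ with $g\in U$ and $u\neq0$, so their number is
$$
M=q^2(q-1)/48 .
$$
By (\ref{eqZ}), exactly $q(q-1)/3=16M/q$ of them are not clean. Every pair in a clean cell is an arrow of $\la$.

\begin{prop}\label{propBase}
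There is a triangle presentation $\cT_0$ compatible with $\la$ in which each clean cell is decomposed by the triples
\begin{equation}\label{eqClean}
(g,\ gd_v,\ gd_vd_{\omega v}),\qquad g\in C,\ v\in\F_4^\times u .
\end{equation}
\end{prop}

\begin{proof}
Consider first the rotations of the triples
$$
(p,p,p),\qquad(\infty,\infty_x,z_x),\qquad(\infty_x,\ z_xd_u,\ z_xd_u^2),\qquad(z_x,\ z_xd_u^2,\ z_xd_u^3),
$$
where $p\in P$, $x\in F$ and $u\neq0$. By (\ref{eqZ}), for given $u\neq 0$ the points $z_xd_u^i$, with $x\in F$ and $1\leq i\leq3$, are distinct and lie outside $Z$. Comparing with (\ref{eqArrows}), we see that these triples account exactly once for every loop, for every other arrow with an end outside $U$, for every other arrow starting in $Z$, and for the arrows $z_xd_u^i\to z_xd_u^{i+1}$ with $1\leq i\leq3$. The remaining arrows form the set
$$
E=\{(g,gd_u)\mid u\neq0,\ g\langle d_u\rangle\cap Z=\emptyset\}.
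$$

We decompose $E$ one cell at a time. A clean cell is contained in $E$, and by (\ref{eqH}) the triples (\ref{eqClean}) decompose it. Suppose now that $C$ contains a point $z\in Z$, which is then unique. Write $[i,j]=zd_u^id_{\omega u}^j$, where $i$ and $j$ are read modulo $4$. The pairs of the cell which belong to $E$ are
\begin{align*}
[i,j]&\to[i+1,j] && (j\neq0),\\
[i,j]&\to[i,j+1] && (i\neq0),\\
[i+1,j+1]&\to[i,j] && (i\neq j),
\end{align*}
with $0\leq i,j\leq3$. They are decomposed by the rotations of
\begin{align*}
&([i,j],\ [i+1,j],\ [i+1,j+1]), && 0\leq i<j\leq3,\\
&([i,j],\ [i,j+1],\ [i+1,j+1]), && 0\leq j<i\leq3 .
\end{align*}
Indeed, the arrow $[i,j]\to[i+1,j]$ with $j\neq 0$ occurs in the first family if $i<j$, and in the second family, with parameters $(i,j-1)$, if $i\geq j$. The arrows of the second kind are treated symmetrically, and those of the third kind visibly occur. As there are $12$ triples and $36$ arrows, each arrow occurs exactly once.
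\end{proof}

\subsection{Switches}
Call a pair $(u,v)$ \textit{admissible} if $u$ and $v$ are linearly independent over $\F_4$ and satisfy (\ref{eqTri}). By (\ref{eqd}), the equation says that $d_ud_vd_{u+v}=1$. Hence $(v,u+v)$ and $(u+v,u)$ are also admissible, and so is $(tu,tv)$ for $t\in\F_4^\times$.

Given an admissible pair, let $W=\F_4u+\F_4v$, and let $W'$ be the $\F_4$-span of all products $x*y$ with $x,y\in W$. The space $W'$ is spanned by $u*u$, $u*v$, $v*u$, $v*v$, so it has dimension at most $3$ by (\ref{eqTri}). Therefore $G_W=W\times W'$ is a subgroup of $U$ of order at most $4^5$. It contains $H_u$, $H_v$ and $H_{u+v}$.

\begin{defn}
Let $(u,v)$ be admissible, and let $C$ be a left coset of $G_W$. The set of rotations of the triples
$$
(g,\ gd_{tu},\ gd_{tu}d_{tv}),\qquad g\in C,\ t\in\F_4^\times,
$$
is called a \textit{switch}. Its \textit{support} is the set of pairs $(g,gd_y)$ with $g\in C$ and $y\in\F_4^\times u\cup\F_4^\times v\cup\F_4^\times(u+v)$.
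\end{defn}

\begin{lem}\label{lemSwitch}\hfill
\begin{enumerate}
\item A switch is a decomposition of its support, and the support is a union of at most $192$ cells.
\item Distinct switches have no triple in common, and no switch contains a triple of the form (\ref{eqClean}).
\item Each cell is contained in the support of exactly $r-1$ switches.
\end{enumerate}
\end{lem}

\begin{proof}
The switch consists of the triples $(g,gd_y,gd_yd_{y'})$, where $g\in C$ and $(y,y')$ is one of the nine $\F_4^\times$-multiples of $(u,v)$, $(v,u+v)$, $(u+v,u)$. The nine elements $y$ are distinct, so the switch decomposes its support. The support is a union of $3\cdot\#C/16\leq192$ cells. This proves (1).

Any of the nine pairs $(y,y')$, together with the coset of any $g\in C$, defines the same switch. So a switch is determined by each of its triples. Moreover $y'\notin\F_4y$, whereas $y'=\omega y$ in (\ref{eqClean}). This proves (2).

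Finally, fix a pair $(g,gd_u)$ in a given cell. By (1) and (2), the switches whose support contains the cell correspond bijectively to the triples $(g,gd_u,gd_ud_v)$ with $(u,v)$ admissible. There are $r-1$ of these by Lemma \ref{lemStar} (3).
\end{proof}

\section{Proof of the main theorem}\label{sProof}

We begin with the lower bound, keeping the notation of Section \ref{sTF}.

\begin{prop}\label{propCount}
Assume $q\geq2^{16}$, and let $m=\lfloor M/40000\rfloor$. There are at least $(r-1)^m$ triangle presentations compatible with $\la$.
\end{prop}

\begin{proof}
We successively choose $m$ switches whose supports are pairwise disjoint and consist of clean cells. By Lemma \ref{lemSwitch}, there are at least $(r-1)M/192$ switches in total. At each step at most $16M/q+192m$ cells have to be avoided, and each of them excludes $r-1$ switches. Since
$$
\frac1{192}-\frac{16}{q}\geq\frac{193}{40000},
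$$
at least $(r-1)m$ choices remain. The number of unordered families obtained is thus at least $(r-1)^mm^m/m!\geq(r-1)^m$.

Given such a family, remove from $\cT_0$ the triples (\ref{eqClean}) of all cells in the supports, and insert the switches. By Proposition \ref{propBase} and Lemma \ref{lemSwitch} (1), the result is a triangle presentation $\cT$. By Lemma \ref{lemSwitch} (2), the set $\cT\setminus\cT_0$ is the union of the chosen switches, and it determines the family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
In Proposition \ref{propCount} we have $m=(1+o(1))q^3/1920000$ and $r-1\geq r^{3/4}$. So for large $q$ there are at least $r^{3.5\cdot10^{-7}q^3}$ triangle presentations compatible with $\la$. Since $q^{O(q^2\log q)}=2^{o(q^3)}$, part (2) follows from Proposition \ref{propQI} (1).

For part (1), by Theorem \ref{thmCMSZ} it is enough to count triangle presentations with point set $P=\{1,\dots,N\}$. The set of arrows determines $\Pi$ and $\la$. It can be viewed as a bipartite graph on two copies of $P$, and this graph has no $4$-cycles. Kleitman and Winston \cite{KlW} proved that there are $2^{O(n^{3/2})}$ graphs without $4$-cycles on $n$ labelled vertices. Hence there are $2^{O(q^3)}$ possible sets of arrows.

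Fix one of them, and let $X$ be its $N\times N$ adjacency matrix. All row and column sums of $X$ equal $q+1$, and $XX^t=qI+J$, where $J$ is the all-ones matrix. Thus $X$ has the eigenvalue $q+1$ on the constant vectors, and is $\sqrt q$ times an isometry on their orthogonal complement. The number of triples with $x\to y\to z\to x$ is therefore
$$
\mathrm{tr}(X^3)\leq(q+1)^3+(N-1)q^{3/2}=O(q^{7/2}).
$$
A triangle presentation consists of $N(q+1)$ such triples, at most $N$ of which are constant. So it is a union of at most $k$ rotation classes, where
$$k=\lfloor N(q+1)/3\rfloor+N=q^3/3+O(q^2).$$
For $n\geq k$, a set with at most $n$ elements has at most $(3n/k)^k$ subsets of size at most $k$. Hence the number of presentations with the given arrows is at most $(O(\sqrt q))^k=q^{q^3/6}\,2^{O(q^3)}$, which proves (1).

The last assertion of the theorem is obtained by taking $e=3$.
\end{proof}

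It remains to prove Proposition \ref{propOdd}. From here on $q\equiv1\pmod6$, $F=\F_q$, and $\Pi$ is the plane $\mathbb P^2(F)$, with coordinates indexed by $\Z/3\Z$. Let $\omega\in F$ be a primitive cube root of unity. We use a split version of the Singer-cycle construction of \cite{CMSZ}, in which each coordinate line carries a permutation that we are free to vary.

Call a permutation $\pi$ of $F^\times$ \textit{balanced} if $a+\pi(a)+\pi^2(a)=0$ for all $a$, and in that case put
$$R(\pi)=\{\pi(a)/a\mid a\in F^\times\}\subset F\setminus\{0,-1\}.$$
This set is invariant under the map $\tau(u)=-1-1/u$, because
\begin{equation}\label{eqTau}
\pi^2(a)/\pi(a)=\tau(\pi(a)/a).
\end{equation}
The map $\tau$ has order $3$, and its fixed points are $\omega$ and $\omega^2$. Denote the coordinate points of $\Pi$ by $c_0,c_1,c_2$.

\begin{lem}\label{lemTorus}
Let $\pi_0,\pi_1,\pi_2$ be balanced permutations such that the sets $R(\pi_i)$ are pairwise disjoint. One can attach to them a triangle presentation $\cT$ over $\Pi$ in such a way that $m_{c_0}(\cT)$ determines the map $a\mapsto\pi_0(-\pi_0(a))$.
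\end{lem}

\begin{proof}
Let $T$ be the group of points with non-zero coordinates, under coordinatewise multiplication, and let $D=\{h\in T\mid h_0+h_1+h_2=0\}$. Define $\rho:D\to D$ by $(\rho h)_j=h_{j+1}$, so that $h\cdot\rho h\cdot\rho^2h=1$. Put $p_i(x)=x_{i+2}/x_{i+1}$. Each $p_i$ maps $D$ bijectively onto $F\setminus\{0,-1\}$, and on $D$ we have
\begin{equation}\label{eqp}
p_i\circ\rho=p_{i+1}=\tau\circ p_i .
\end{equation}
For $a\in F^\times$, let $\eta_i(a)\in D$ be the element with $p_i(\eta_i(a))=\pi_i(a)/a$. By (\ref{eqTau}) and (\ref{eqp}), $\eta_i(\pi_i(a))=\rho\,\eta_i(a)$. The image of $\eta_i$ is thus $\rho$-invariant, and $p_0$ maps it onto $R(\pi_i)$. So the three images are disjoint. Define $f_i:T\to T$ by $f_i(x)=x\,\eta_i(p_i(x))$. With $h=\eta_i(p_i(x))$, we have
\begin{equation}\label{eqf}
p_i(f_i(x))=\pi_i(p_i(x)),\qquad f_i^2(x)=x\cdot h\cdot\rho h,\qquad f_i^3(x)=x .
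\end{equation}

For $a\in F^\times$, let $b_i(a)$ be the point with $x_i=0$ and $p_i(x)=a$. Define a bijection from points to lines by
\begin{align*}
\la(x)&=\{y\mid \textstyle\sum_j y_j/x_j=0\}=xD\cup\{b_i(-p_i(x))\mid i\in\Z/3\Z\}\quad(x\in T),\\
\la(c_i)&=\{y\mid y_i=0\}=\{c_{i+1},c_{i+2}\}\cup\{b_i(a)\mid a\in F^\times\},
\end{align*}
and $\la(b_i(-\pi_i(a)))=L_i(a)$, where
$$
L_i(a)=\{y\mid y_{i+2}=ay_{i+1}\}=\{c_i,\ b_i(a)\}\cup\{x\in T\mid p_i(x)=a\}.
$$
Consider the rotations of $(c_0,c_1,c_2)$, of $(c_0,c_2,c_1)$, and of
$$
(c_i,\ b_i(-\pi_i(a)),\ b_i(a)),\qquad(b_i(-\pi_i(a)),\ x,\ f_i(x)),
$$
where $i\in\Z/3\Z$, $a\in F^\times$, $x\in T$ and $p_i(x)=a$. By (\ref{eqf}), they account exactly once for each arrow with an end outside $T$. They also account exactly once for each arrow $x\to f_i(x)$, since $f_0(x),f_1(x),f_2(x)$ are distinct.

The arrows with both ends in $T$ are decomposed by the triples $(x,\ xh,\ x\cdot h\cdot\rho h)$, with $x\in T$ and $h\in D$. By (\ref{eqf}), those which begin with an arrow $x\to f_i(x)$ are the triples $(x,f_i(x),f_i^2(x))$, and these form a set closed under rotations. Discarding them leaves a decomposition of the arrows not yet used. This completes the construction of $\cT$.

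For the last assertion, note that $\la(b_0(-\pi_0(a)))=L_0(a)$. So the unique pair in $m_{c_0}(\cT)$ with second entry $L_0(a)$ has first entry $b_0(-\pi_0(-\pi_0(a)))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propOdd}]
Take $\pi_1(a)=\omega^2a$, so that $R(\pi_1)=\{\omega^2\}$. Let $g\in F^\times$ be a non-cube. By Hasse's bound, the curve $1+gX^3+g^2Y^3=0$ has $q+O(\sqrt q)$ points over $F$. Hence, for large $q$, there are $s,t\in F^\times$ such that $1+s+t=0$, $s^3\neq1$, and $1,s,t$ represent the three cosets of the cubes. Let $\pi_2$ be the permutation with cycles $(a,sa,ta)$, where $a$ runs through the non-zero cubes. It is balanced, and $R(\pi_2)$ is the $\tau$-orbit of $s$, which contains neither $\omega$ nor $\omega^2$.

We now vary $\pi_0$. Let $n=\lfloor q/100\rfloor$. Choose successively triples $(u_j,v_j,w_j)$ in $F^\times$, $1\leq j\leq n$, such that $u_j+v_j+w_j=0$, $v_j/u_j\notin R(\pi_2)$, and the $3n$ entries lie in distinct cosets of the group of sixth roots of unity. At each step, the number of choices for $(u_j,v_j)$ is at least
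$$
q^2-3q(18n+1)-18q-3q\geq q^2/3
$$
for large $q$. Let $\pi_0$ have the cycles $(\omega^ku_j,\omega^kv_j,\omega^kw_j)$, for $1\leq j\leq n$ and $k=0,1,2$. Let $Y$ be the union of these cycles, and put $\pi_0(a)=\omega a$ for $a\notin Y$. Then $\pi_0$ is balanced, and $R(\pi_0)$ consists of $\omega$ and the $\tau$-orbits of the $v_j/u_j$. It is therefore disjoint from $R(\pi_1)$ and $R(\pi_2)$.

Each $\pi_0$ arises from at most $9^nn!$ sequences of triples, so we obtain at least $(q^2/(27n))^n\geq q^n$ permutations. As $Y\cap(-Y)=\emptyset$, we have
$$\pi_0(-\pi_0(a))=-\omega\,\pi_0(a)\qquad\text{for } a\in Y.$$
Thus, for the presentations given by Lemma \ref{lemTorus}, the sets $Y$ and $m_{c_0}(\cT)$ together determine $\pi_0$. There are at most $2^q$ sets $Y$, so $m_{c_0}(\cT)$ takes at least $2^{-q}q^n$ values. The result now follows from Proposition \ref{propQI} (2).
\end{proof}

\end{document}
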